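\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{float}
\usepackage{algorithm,algorithmic}
\usepackage[colorlinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\inner}[2]{\langle #1,#2\rangle}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\intr}{int}
\DeclareMathOperator*{\argmin}{argmin}
\DeclareMathOperator*{\argmax}{argmax}
\DeclareMathOperator*{\Argmin}{Argmin}

\begin{document}
\title{Worst-case complexity of the analytic center cutting-plane method}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
This paper studies the iteration-complexity of the analytic center cutting-plane method (ACCPM) for finding a point in a convex subset of $[0,1]^n$ that contains a ball of radius $\eps$. The bound known since the 1990s is polynomial in $n$ and $1/\eps$, and it has been open whether the method, which keeps all of its cuts, is polynomial in $n$ and $L=\ln(1/\eps)$. We show that it is not, even in the plane. More precisely, for every $n\ge2$, the logarithm of the worst-case number of iterations is $\Theta(\ln n+\min\{L,\sqrt{nL}\})$. The complexity is therefore $\exp(\Theta(\sqrt L))$ in every fixed dimension $n\ge 2$, and it is exponential in $n$ when $\eps=2^{-n}$. ACCPM can be viewed as a one-cut scheme with logarithmic cuts, whose dual is the conditional gradient method with stepsize $1/(m+1)$. We also give a remedy: with a suitable constant stepsize, the method makes a polynomial number of oracle calls without ever discarding a cut.
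\end{abstract}

\section{Introduction}

This paper is concerned with the convex feasibility problem
\begin{equation}\label{eq:cfp}
    \text{find } x\in C,
\end{equation}
where $C\subset[0,1]^n$ is a convex set that contains a Euclidean ball of radius $\eps$ and is accessible only through a separation oracle. The analytic center cutting-plane method (ACCPM) maintains a polytope containing $C$. It queries the point that maximizes the product of the slacks of all inequalities collected so far, and then adds a cut through that point. Our goal is to determine the worst-case number of iterations of this method.

ACCPM goes back to \cite{sonnevend,ghv,ye} and is a standard tool in nondifferentiable optimization and decomposition; see the surveys \cite{gv,mitchell}. Its complexity analysis was initiated in \cite{nesterov95,gly} and continued in \cite{ak}. In particular, \cite{gly} shows that ${\cal O}(n^2/\eps^2)$ iterations suffice for \eqref{eq:cfp}, up to logarithmic factors. This bound is exponential in $L=\ln(1/\eps)$. Bounds polynomial in $n$ and $L$ are known for other methods, such as the analytic center method of \cite{av}, which deletes cuts, and the methods of \cite{vaidya,lsw}, which use different centers. To the best of our knowledge, it has remained open whether ACCPM itself is polynomial, and no lower bound has been available for it beyond the bound $\Omega(nL)$ that holds for every method \cite{ny}.

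This paper answers the question in the negative. Let $N(n,\eps)$ denote the largest number of cuts that ACCPM can receive from the oracle on an instance of \eqref{eq:cfp}. Theorem~\ref{thm:main} shows that for every $n\ge2$ and $\eps\in(0,1/4)$,
\begin{equation}\label{eq:main}
    \ln N(n,\eps)=\Theta\left(\ln n+\min\left\{L,\sqrt{nL}\right\}\right).
\end{equation}
In each fixed dimension $n\ge2$, the complexity is thus $\exp(\Theta(\sqrt L))$. This is larger than every power of $L$, and it is smaller than every positive power of $1/\eps$, which improves on \cite{gly}. When $n\ge L$, the complexity is at least $\eps^{-c}$ for an absolute constant $c>0$, so a polynomial dependence on $1/\eps$ as in \cite{gly} cannot be avoided. The lower bound also holds when the centers are computed only approximately, and when the cuts are given by gradients of a fixed convex function.

A duality is established in \cite{liang} between the one-cut cutting-plane scheme and the conditional gradient (CG) method, which builds on \cite{bach}; see also \cite{zgu} for Kelley's method. We observe that ACCPM is a one-cut scheme in which affine cuts are replaced by their logarithms. Its dual is CG over probability measures on cuts, and the stepsize is $1/(m+1)$ when $m$ cuts are present. Both sides of \eqref{eq:main} follow from estimating how much one cut can change the logarithmic potential, whose maximum is a multiple of the dual objective. As in \cite{liang}, the scheme also admits other stepsizes. We show that a suitable constant stepsize gives a method that retains every cut and makes ${\cal O}(n^4\ln^2n\,\ln(n/\eps))$ oracle calls.

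The lower bound rests on a doubling construction. A group of nearly coincident cuts keeps the center away from itself for a number of iterations proportional to the size of the group, whatever the oracle does. The oracle uses this time to place twice as many cuts through a common flat of codimension two. After it zooms in on that flat, the new cuts are nearly coincident in turn. It is well known that repeated constraints displace the analytic center, and \cite{dnt} uses this effect to bend the central path of a linear program whose redundant constraints are given in advance. The difficulty here is that every cut has to pass through a query chosen by the method. Our upper bound localizes the potential and determinant arguments of \cite{nesterov95,gly} to stretches of iterations in which the volume changes little. For lower bounds on two other classical methods, see \cite[Section 3.3.2]{nesterov04} for Kelley's method and \cite{dhr} for Wolfe's method.

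{\bf Organization of the paper.}
Notation is collected in Subsection~\ref{subsec:notation}.
Section~\ref{sec:duality} states ACCPM with general stepsizes and relates it to CG.
Section~\ref{sec:lower} proves the lower bound: Subsection~\ref{subsec:slow} limits the motion of the center, and Subsection~\ref{subsec:oracle} constructs the resisting oracle.
Section~\ref{sec:upper} proves the upper bounds, for the classical stepsize in Subsection~\ref{subsec:classical} and for a constant stepsize in Subsection~\ref{subsec:constant}.
Section~\ref{sec:conclusion} lists the questions left open.
Appendix~\ref{sec:technical} contains two technical lemmas and a deferred proof.

\subsection{Basic definitions and notation}\label{subsec:notation}

We equip $\R^n$ with the standard inner product $\inner{\cdot}{\cdot}$ and write $y^{(c)}$ for the $c$-th coordinate of $y$. The length of an interval $I$ and the cardinality of a finite set $J$ are denoted by $|I|$ and $|J|$. A convex body is a compact convex set with nonempty interior. For a convex body $K$ and an affine function $s$, we write $\intr K$ for the interior, $\vol K$ for the volume, and
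\[
\osc_K(s):=\max_{y\in K}s(y)-\min_{y\in K}s(y).
\]
We adopt the convention that $\ln r=-\infty$ for $r\le0$. Throughout the paper, $L:=\ln(1/\eps)$, and the constants hidden in ${\cal O}$ and $\Theta$ are absolute unless the dimension is said to be fixed.

\section{Duality between ACCPM and CG}\label{sec:duality}

We study problem \eqref{eq:cfp} under the following conditions:
\begin{itemize}
    \item[(A1)] $n\ge2$, and $C\subset[0,1]^n$ is convex and contains a closed ball of radius $\eps\in(0,1/4)$;
    \item[(A2)] given a point $x$, the oracle either confirms that $x\in C$ or returns a unit vector $a$ such that $\inner{a}{y-x}\ge0$ for every $y\in C$.
\end{itemize}
A \emph{cut} is an affine function that has a unit gradient and is nonnegative on $C$. The set of all cuts is denoted by ${\cal S}$. The first $2n$ cuts $s_1,\ldots,s_{2n}$ are the functions $y^{(c)}$ and $1-y^{(c)}$, which define the cube. We index the iterations by the number $m$ of cuts present, and we write $a_i$ for the gradient of $s_i$.

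\begin{algorithm}[H]
\caption{Analytic Center Cutting-Plane, ACCPM$(\{\tau_m\})$}\label{alg:accpm}
\begin{algorithmic}
\REQUIRE given $\{\tau_m\}\subset(0,1)$, set $\Gamma_{2n}=-\frac1{2n}\sum_{i=1}^{2n}\ln s_i$;
\FOR{$m=2n,2n+1,\cdots$}
\STATE {\bf 1.} compute $x_m=\argmin_y\Gamma_m(y)$ and call the oracle at $x_m$;
\STATE {\bf 2.} if the oracle confirms that $x_m\in C$, then stop; otherwise, receive $a_{m+1}$ and set
\begin{equation}\label{eq:onecut}
    s_{m+1}(\cdot)=\inner{a_{m+1}}{\cdot-x_m},\qquad \Gamma_{m+1}=\tau_m\Gamma_m+(1-\tau_m)(-\ln s_{m+1}).
\end{equation}
\ENDFOR
\end{algorithmic}
\end{algorithm}

Define
\[
K_m:=\{y\in\R^n:s_i(y)\ge0,\ i=1,\ldots,m\},\qquad V_m:=\vol K_m.
\]
The function $\Gamma_m$ is finite exactly on $\intr K_m$, is strictly convex there, and tends to $+\infty$ at the boundary. Hence $x_m$ is well defined and lies in $\intr K_m$. The ball in (A1) contains a cube of side $2\eps/\sqrt n$, and so
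\begin{equation}\label{ineq:vol}
    (\eps/\sqrt n)^n\le V_m\le1.
\end{equation}
We say that a run \emph{reaches} $m$ if it generates $s_m$. We also introduce the weights
\begin{equation}\label{eq:weights}
    w_1=\cdots=w_{2n}=1,\qquad A_{2n}=2n,\qquad A_{m+1}=\frac{A_m}{\tau_m},\qquad w_{m+1}=A_{m+1}-A_m.
\end{equation}
The \emph{classical} ACCPM is the case $\tau_m=m/(m+1)$. In this case all weights equal one, and $x_m$ maximizes $\prod_{i\le m}s_i$ over $K_m$. The quantity $N(n,\eps)$ is the supremum of $m-2n$ over all indices $m$ reached by the classical method on instances satisfying (A1) and (A2).

The update \eqref{eq:onecut} is the one-cut scheme of \cite{liang}, with $-\ln s_{m+1}$ in place of a linearization. To describe its dual, let $\Pi$ be the set of finitely supported probability measures on ${\cal S}$, and let $\mathbf 1_s$ be the point mass at $s$. Consider
\begin{equation}\label{eq:dual}
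    \inf_{\pi\in\Pi}\left\{\Psi(\pi):=\sup_{y\in[0,1]^n}\Lambda(y,\pi)\right\},\qquad \Lambda(y,\pi):=\sum_{s:\,\pi(s)>0}\pi(s)\ln s(y).
\end{equation}
The function $\Psi$ is convex. If $\bar x$ attains the supremum for $\pi$, then $\Lambda(\bar x,\cdot)$ is an affine minorant of $\Psi$, possibly taking the value $-\infty$, that is exact at $\pi$. CG minimizes this linearization over $\Pi$ and moves toward the minimizer.

\begin{algorithm}[H]
\caption{Conditional Gradient for \eqref{eq:dual}, CG$(\{\tau_m\})$}\label{alg:cg}
\begin{algorithmic}
\REQUIRE given $\{\tau_m\}\subset(0,1)$, let $\pi_{2n}$ be uniform on $\{s_1,\ldots,s_{2n}\}$;
\FOR{$m=2n,2n+1,\cdots$}
\STATE compute
\[
\bar x_m=\argmax_y\Lambda(y,\pi_m),\qquad \bar s_m\in\Argmin_{s\in{\cal S}}\ln s(\bar x_m),\qquad \pi_{m+1}=\tau_m\pi_m+(1-\tau_m)\mathbf 1_{\bar s_m}.
\]
\ENDFOR
\end{algorithmic}
\end{algorithm}

The next result is the counterpart for logarithmic cuts of the duality theorem in \cite[Section 3]{liang}. It identifies the separation oracle with the linear minimization oracle of CG.

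\begin{theorem}\label{thm:duality}
Consider a run of ACCPM$(\{\tau_m\})$. As long as the run continues, $\bar s_m=s_{m+1}$ is a valid choice in CG$(\{\tau_m\})$, and with this choice we have
\begin{equation}\label{eq:correspond}
    \pi_m=\frac1{A_m}\sum_{i=1}^m w_i\mathbf 1_{s_i},\qquad \Gamma_m=-\Lambda(\cdot,\pi_m),\qquad \bar x_m=x_m.
\end{equation}
\end{theorem}

\begin{proof}
The first two identities hold for $m=2n$, and the second one always implies the third. Assume that \eqref{eq:correspond} holds for some $m$ and that $s_{m+1}$ is generated. Then $\ln s_{m+1}(\bar x_m)=\ln 0=-\infty$, so $s_{m+1}$ solves the linear subproblem of CG. Since $\tau_m=A_m/A_{m+1}$ and $1-\tau_m=w_{m+1}/A_{m+1}$, the first identity holds for $m+1$. The second one follows from \eqref{eq:onecut} and the linearity of $\Lambda$ in $\pi$.
\end{proof}

\subsection{Primal-dual estimates}

It is convenient to scale the dual objective by $A_m$. In view of Theorem~\ref{thm:duality}, we set
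\begin{equation}\label{eq:P}
    P_m(y):=A_m\Lambda(y,\pi_m)=\sum_{i=1}^m w_i\ln s_i(y),\qquad P_m^*:=A_m\Psi(\pi_m)=\max_yP_m(y).
\end{equation}
For $z\in\intr K_m$, the scaled primal-dual gap of the pair $(z,\pi_m)$ is
\begin{equation}\label{eq:gap}
    D_m(z):=P_m^*-P_m(z)=\sum_{i=1}^m w_i\ln\frac{s_i(x_m)}{s_i(z)}\ge0.
\end{equation}
The following lemma describes the effect of one CG step on this gap and on the center.

\begin{lemma}\label{lem:step}
If a run of Algorithm~\ref{alg:accpm} reaches $m+1>2n$, then:
\begin{itemize}
    \item[(a)] for every $z\in\intr K_{m+1}$,
    \[
    D_{m+1}(z)\le D_m(z)+w_{m+1}\ln\frac{s_{m+1}(x_{m+1})}{s_{m+1}(z)};
    \]
    \item[(b)] the centers satisfy
    \[
    \sum_{i=1}^m w_i\frac{\inner{a_i}{x_{m+1}-x_m}^2}{s_i(x_m)\,s_i(x_{m+1})}=w_{m+1}.
    \]
\end{itemize}
\end{lemma}

\begin{proof}
(a) We have $P_{m+1}^*=P_m(x_{m+1})+w_{m+1}\ln s_{m+1}(x_{m+1})$ and $P_m(x_{m+1})\le P_m^*$. Subtracting $P_{m+1}(z)$ gives the statement.

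(b) The optimality condition $\sum_{i\le m}w_ia_i/s_i(x_m)=0$ implies that
\begin{equation}\label{eq:certificate}
    \sum_{i=1}^m w_i\frac{s_i(y)}{s_i(x_m)}=A_m\qquad\forall y\in\R^n.
\end{equation}
Let $u_i=s_i(x_{m+1})/s_i(x_m)$ for $i\le m$. Taking $y=x_{m+1}$ in \eqref{eq:certificate} gives $\sum_{i\le m}w_iu_i=A_m$. Using \eqref{eq:certificate} at index $m+1$ with $y=x_m$, and recalling that $s_{m+1}(x_m)=0$, we get $\sum_{i\le m}w_i/u_i=A_{m+1}$. Hence $\sum_{i\le m}w_i(u_i+1/u_i-2)=w_{m+1}$. This is (b), because $u_i+1/u_i-2=(u_i-1)^2/u_i$.
\end{proof}

\section{Lower complexity bound}\label{sec:lower}

In this section all weights equal one. We allow inexact centers: the queries $x_m$ may be chosen by any deterministic rule such that
\begin{equation}\label{ineq:approx}
    P_m(x_m)\ge P_m^*-1,
\end{equation}
and $s_{m+1}$ passes through the point $x_m$ that was actually queried. Condition \eqref{ineq:approx} holds for the exact center. It also holds whenever the Newton decrement of $-P_m$ at $x_m$ is at most $3/4$ (see \cite[Section 4.1]{nesterov04}). Multiplying a cut by a positive number changes neither $K_m$ nor \eqref{ineq:approx}, so we specify cuts only up to a positive factor.

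We fix an integer $M>2n$, which serves as a budget on the number of cuts, and set
\begin{equation}\label{eq:B}
    B:=e^2M,\qquad \delta:=\frac1{4B^4}.
\end{equation}
Note that $B\ge4e^2$.

\subsection{Slow motion of the center}\label{subsec:slow}

Lemma~\ref{lem:step}(a) bounds the dual objective after a CG step from above. Part (b) of the next lemma is the reverse estimate. It is obtained by moving the primal point with the same stepsize $1/(m+1)$.

\begin{lemma}\label{lem:reverse}
The following statements hold:
\begin{itemize}
    \item[(a)] if $m\le M$, then $s_i(y)\le B\,s_i(x_m)$ for every $y\in K_m$ and $i\le m$;
    \item[(b)] if $m+1\le M$, then for every $y\in\intr K_{m+1}$,
    \[
    P_{m+1}(x_{m+1})\ge P_m(x_m)+\ln s_{m+1}(y)-\ln B.
    \]
\end{itemize}
\end{lemma}

\begin{proof}
(a) We may assume that $s_i(y)>0$. The point $y'=(1-1/m)x_m+y/m$ satisfies $s_i(y')\ge s_i(y)/m$ and $s_j(y')\ge(1-1/m)s_j(x_m)$ for every $j\le m$. Using \eqref{ineq:approx} and the inequality $(m-1)\ln(1-1/m)\ge-1$, we obtain
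\[
1\ge P_m(y')-P_m(x_m)\ge-1+\ln\frac{s_i(y)}{m\,s_i(x_m)},
\]
which proves (a).

(b) The point $y'=(mx_m+y)/(m+1)$ satisfies $s_j(y')\ge m\,s_j(x_m)/(m+1)$ for $j\le m$, and $s_{m+1}(y')=s_{m+1}(y)/(m+1)$. Using \eqref{ineq:approx} and the inequality $m\ln(m/(m+1))\ge-1$, we obtain
\[
P_{m+1}(x_{m+1})\ge P_{m+1}(y')-1\ge P_m(x_m)-2+\ln\frac{s_{m+1}(y)}{m+1},
\]
which proves (b).
\end{proof}

The following proposition says that the center cannot approach all members of a group $J$ of cuts within $2|J|$ iterations. It makes no assumption on the directions of the cuts added in the meantime.

\begin{proposition}\label{prop:slow}
Let $2n\le k\le m\le M$, and let $J\subset\{1,\ldots,k\}$ be nonempty with $m-k\le2|J|$. Then there exists $i\in J$ such that
\[
s_i(x_m)\ge B^{-4}s_i(y)\qquad\forall y\in K_k.
\]
\end{proposition}

\begin{proof}
Let $u_i=s_i(x_m)/s_i(x_k)>0$ for $i\le k$. Applying Lemma~\ref{lem:reverse}(b) with $y=x_m$ at the indices $k,\ldots,m-1$ and summing, we have
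\[
P_m(x_m)\ge P_k(x_k)+\sum_{j=k+1}^m\ln s_j(x_m)-(m-k)\ln B.
\]
The terms with $j>k$ appear on both sides. Cancelling them gives
\begin{equation}\label{ineq:all}
    \sum_{i=1}^k\ln u_i\ge-(m-k)\ln B\ge-2|J|\ln B.
\end{equation}
Next, we compare $x_k$ with the midpoint of $x_k$ and $x_m$. By \eqref{ineq:approx} and the inequalities $(1+u)/2\ge1/2$ and $(1+u)/2\ge\sqrt u$,
\begin{equation}\label{ineq:others}
    1\ge\sum_{i=1}^k\ln\frac{1+u_i}2\ge-|J|\ln2+\frac12\sum_{i\le k,\ i\notin J}\ln u_i.
\end{equation}
Combining \eqref{ineq:all} and \eqref{ineq:others}, and using $|J|\ge1$ and $B\ge4e^2$, we obtain
\[
\sum_{i\in J}\ln u_i\ge-2|J|\ln B-2-2|J|\ln2\ge-|J|\ln(4e^2B^2)\ge-3|J|\ln B.
\]
Hence $u_i\ge B^{-3}$ for some $i\in J$. The conclusion now follows from Lemma~\ref{lem:reverse}(a) at index $k$.
\end{proof}

\subsection{A resisting oracle}\label{subsec:oracle}

The oracle maintains a box $Q=I_1\times\cdots\times I_n$, where each $I_c$ is a closed interval of positive length. Initially $Q=[0,1]^n$, and the intervals can only shrink. Each query is answered by a cut that vanishes at the query and is nonnegative on the current box. Thus $Q\subset K_m$ at all times, and the next query is always defined. The construction is halted, wherever it stands, as soon as $s_M$ has been generated. The set $C$ is chosen afterwards inside the final box.

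The first subroutine makes the polytope not much wider than the box in a given coordinate. It may use many cuts, which only brings the run closer to the budget.

\begin{algorithm}[H]
\caption{Localize$(c)$}\label{alg:localize}
\begin{algorithmic}
\STATE {\bf 1.} while the query $x$ satisfies $x^{(c)}\notin I_c$, answer with the function $\pm(y^{(c)}-x^{(c)})$ that is nonnegative on $Q$;
\STATE {\bf 2.} split $I_c$ at $x^{(c)}$, replace $I_c$ by a longer part, and answer with the function $s(y)=\pm(y^{(c)}-x^{(c)})$ that is nonnegative on $Q$;
\STATE {\bf 3.} repeat step 1, and return without answering the first query $x$ with $x^{(c)}\in I_c$.
\end{algorithmic}
\end{algorithm}

\begin{lemma}\label{lem:localize}
Localize$(c)$ preserves the inclusion $Q\subset K_m$, changes no interval other than $I_c$, and reduces $|I_c|$ by a factor of at most $2$. If it returns when $m$ cuts are present, then
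\begin{equation}\label{ineq:localized}
    |y^{(c)}-\tilde y^{(c)}|\le B|I_c|\qquad\forall y,\tilde y\in K_m.
\end{equation}
\end{lemma}

\begin{proof}
Only \eqref{ineq:localized} needs proof. The cut $s$ of step 2 vanishes when $y^{(c)}$ is an endpoint of $I_c$, and the pending query satisfies $x_m^{(c)}\in I_c$. Hence $s(x_m)\le|I_c|$. By Lemma~\ref{lem:reverse}(a), we have $0\le s\le B|I_c|$ on $K_m$, which implies \eqref{ineq:localized}.
\end{proof}

We now formalize the notion of nearly coincident cuts. Suppose that $m$ cuts are present and that $I_t=[\alpha,\alpha+\ell]$. A nonempty set $J\subset\{1,\ldots,m\}$ is a \emph{wall in coordinate $t$} if the cuts $s_i$, $i\in J$, can be scaled by positive factors so that
\begin{equation}\label{ineq:wall}
    \left|s_i(y)-(y^{(t)}-\alpha)\right|\le\delta\ell\qquad\forall y\in K_m,\ i\in J.
\end{equation}
A wall remains a wall when cuts are added, provided that $I_t$ does not change. The second subroutine trades a wall for one of twice the size in another coordinate.

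\begin{algorithm}[H]
\caption{Double$(t,v,J)$}\label{alg:double}
\begin{algorithmic}
\REQUIRE a wall $J$ in coordinate $t$, and a coordinate $v\ne t$
\STATE {\bf 1.} call Localize$(v)$, and then write $I_t=[\alpha,\alpha+\ell]$ and $I_v=[\beta,\beta+h]$;
\STATE {\bf 2.} set $\ell'=\delta^2\ell/(4B^2)$, $I_t\leftarrow[\alpha,\alpha+\ell']$, and $I_v\leftarrow[\beta+\delta h/4,\,\beta+h]$;
\STATE {\bf 3.} answer each of the next $2|J|$ queries $x$ with
\begin{equation}\label{eq:pencil}
    s(y)=(y^{(v)}-\beta)-\sigma\,(y^{(t)}-\alpha),\qquad \sigma=\frac{x^{(v)}-\beta}{x^{(t)}-\alpha};
\end{equation}
\STATE {\bf 4.} call Localize$(t)$;
\ENSURE the set $J'$ of indices of the cuts generated in step 3.
\end{algorithmic}
\end{algorithm}

\begin{lemma}\label{lem:double}
Double$(t,v,J)$ is well defined and preserves the inclusion $Q\subset K_m$. It reduces $|I_t|$ by a factor of at most $128B^{10}$ and $|I_v|$ by a factor of at most $4$, and it changes no other interval. If it returns, then $J'$ is a wall in coordinate $v$ and $|J'|=2|J|$.
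\end{lemma}

\begin{proof}
Let $k$ be the number of cuts after step 1. Since step 1 does not change $I_t$, inequality \eqref{ineq:wall} holds on $K_k$. At that moment $K_k$ contains $Q$. It therefore contains a point $\bar y$ with $\bar y^{(t)}=\alpha+\ell$ and $\bar y^{(v)}=\beta$, and $s_i(\bar y)\ge(1-\delta)\ell$ for every $i\in J$.

Consider a query $x_m$ of step 3, so that $k\le m<k+2|J|$, and assume inductively that the earlier answers of step 3 are well defined and nonnegative on $Q$. By Proposition~\ref{prop:slow} and \eqref{eq:B}, some $i\in J$ satisfies
\[
s_i(x_m)\ge4\delta\,s_i(\bar y)\ge4\delta(1-\delta)\ell\ge3\delta\ell.
\]
Since $x_m\in K_k$, it follows from \eqref{ineq:wall} that $x_m^{(t)}-\alpha\ge2\delta\ell$. Moreover, \eqref{ineq:localized} applied to $x_m$ and $\bar y$ gives $|x_m^{(v)}-\beta|\le Bh$. Hence the function $s$ in \eqref{eq:pencil} is well defined and vanishes at $x_m$, and $|\sigma|\le Bh/(2\delta\ell)$. By the choice of $\ell'$, we conclude that
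\begin{equation}\label{ineq:tilt}
    |y^{(t)}-\alpha|\le2B\ell'\quad\Longrightarrow\quad\left|s(y)-(y^{(v)}-\beta)\right|\le\frac{Bh}{2\delta\ell}\cdot2B\ell'=\frac{\delta h}4.
\end{equation}
After step 2, every $y\in Q$ satisfies $|y^{(t)}-\alpha|\le\ell'$ and $y^{(v)}-\beta\ge\delta h/4$. So \eqref{ineq:tilt} shows that $s\ge0$ on $Q$, which completes the induction.

Now suppose that step 4 returns with $m$ cuts present. Then $I_t\subset[\alpha,\alpha+\ell']$, and \eqref{ineq:localized} together with $Q\subset K_m$ gives $|y^{(t)}-\alpha|\le(B+1)\ell'\le2B\ell'$ for every $y\in K_m$. By \eqref{ineq:tilt}, each cut $s$ of step 3 satisfies
\[
\left|s(y)-\left(y^{(v)}-\beta-\frac{\delta h}4\right)\right|\le\frac{\delta h}2\le\delta|I_v|\qquad\forall y\in K_m.
\]
Since $\beta+\delta h/4$ is the left endpoint of $I_v$, the set $J'$ is a wall in coordinate $v$.

Finally, $|I_t|$ stays at least $\ell'/2=\ell/(128B^{10})$, and $|I_v|$ is multiplied by at least $(1-\delta/4)/2\ge1/4$.
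\end{proof}

Repeating the doubling step while cycling through the coordinates gives the following result.

\begin{proposition}\label{prop:lower}
Let $R$ be a positive integer such that $34R\lceil R/n\rceil\le L$. Then, for every deterministic rule satisfying \eqref{ineq:approx}, there is an instance satisfying (A1) and (A2) on which the method receives at least $2^R-2n$ cuts from the oracle.
\end{proposition}

\begin{proof}
We may assume that $M:=2^R>2n$. Let $t_1,t_2,\ldots$ be the periodic sequence $1,\ldots,n,1,\ldots$, whose consecutive terms are distinct because $n\ge2$. The initial cut $y^{(1)}$ alone forms a wall $J_0$ in coordinate $t_1$. In round $r=1,2,\ldots$, the oracle computes $J_r=\text{Double}(t_r,t_{r+1},J_{r-1})$. By Lemma~\ref{lem:double}, round $r$ cannot be completed without generating $2^r$ cuts. Hence $s_M$ is generated in one of the first $R$ rounds.

During these rounds, each coordinate plays each of the roles $t$ and $v$ at most $\lceil R/n\rceil$ times. We have $4\cdot128B^{10}\le B^{12}$ and $\ln B=2+R\ln2\le2.7R$. So every side of the final box $Q$ has length at least
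\[
B^{-12\lceil R/n\rceil}\ge\exp\left(-32.4R\lceil R/n\rceil\right)\ge e^{1.6}\eps>2\eps.
\]
Let $C$ be the closed ball of radius $\eps$ concentric with $Q$, so that $C\subset\intr Q$. Each $s_i$ is nonconstant and nonnegative on $Q$, and hence positive on $C$. Since $s_{m+1}(x_m)=0$, the query $x_m$ lies outside $C$, and the recorded answer complies with (A2) after normalization. The queries are distinct, because $s_{m+1}$ vanishes at $x_m$ and is positive at all later queries. Therefore the recorded answers extend to a separation oracle for $C$, on which the method reaches $M$.
\end{proof}

We can now state the lower bound.

\begin{theorem}\label{thm:lower}
For every $n\ge2$ and $\eps\in(0,1/4)$, we have
\begin{equation}\label{ineq:lower}
    N(n,\eps)\ge\max\left\{n,\ \frac16\,2^{\min\{L/68,\ \sqrt{nL/68}\}}\right\}.
\end{equation}
The same bound holds for every deterministic choice of inexact centers satisfying \eqref{ineq:approx}.
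\end{theorem}

\begin{proof}
For $c=1,\ldots,n$, the oracle may answer the $c$-th query $x$ by the cut $\pm(y^{(c)}-x^{(c)})$ that keeps a longer part of $[0,1]$. The remaining box has sides of length at least $1/2>2\eps$, and so $N(n,\eps)\ge n$.

Let $R$ be the integer part of the exponent in \eqref{ineq:lower}. There is nothing more to prove if $R=0$. Otherwise, $R\lceil R/n\rceil\le R+R^2/n\le L/34$, and Proposition~\ref{prop:lower} gives $N(n,\eps)\ge2^R-2n$. Adding twice the first bound yields $3N(n,\eps)\ge2^R$, which implies \eqref{ineq:lower}.
\end{proof}

A ball admits many separating hyperplanes at a given point, and the oracle above chooses among them. The next result shows that this freedom is inessential. Its proof is given in Subsection~\ref{subsec:pf-function}.

\begin{proposition}\label{prop:function}
The instance in Proposition~\ref{prop:lower} can be chosen so that $C=\{y\in[0,1]^n:f(y)=0\}$ for a convex piecewise linear function $f\ge0$, and so that at each of the first $2^R-2n$ queries, $f$ is positive and differentiable and the oracle returns $-\nabla f/\|\nabla f\|$.
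\end{proposition}

\section{Upper complexity bounds}\label{sec:upper}

We return to Algorithm~\ref{alg:accpm} with exact centers and general stepsizes. The following proposition is the common basis of both upper bounds. It limits the length of a stretch of iterations in which a single point stays well inside all the cuts.

\begin{proposition}\label{prop:stretch}
Suppose that a run reaches $l>k\ge2n$. Let $W$ be a positive integer dividing $l-k$ such that any $W$ consecutive weights among $w_{k+1},\ldots,w_l$ are within a factor of $2$ of each other. Suppose that $z\in\intr K_l$ and $\kappa\ge1$ satisfy
\begin{equation}\label{ineq:kappa}
    \osc_{K_k}(s_i)\le(\kappa-1)\,s_i(z)\qquad\forall i\le l.
\end{equation}
Then
\begin{equation}\label{ineq:stretch}
    \frac W{\ln(W+1)}\le8n\,\kappa^{2A_l/(A_l-A_k)}.
\end{equation}
\end{proposition}

\begin{proof}
Since $z\in K_k$, condition \eqref{ineq:kappa} implies that $s_i(y)\le\kappa s_i(z)$ for every $y\in K_k$ and $i\le l$. In particular, \eqref{eq:gap} gives $D_k(z)\le A_k\ln\kappa$.

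Partition $\{k+1,\ldots,l\}$ into blocks of $W$ consecutive indices, and consider a block $\{p+1,\ldots,q\}$. For $j$ in this block, define
\[
b_j=\frac{a_j}{s_j(z)},\qquad d_j=x_j-x_{j-1},\qquad \mu_j=\inner{b_j}{d_j}=\frac{s_j(x_j)}{s_j(z)}>0.
\]
Both $x_{j-1}$ and $x_j$ lie in $K_k$. Hence \eqref{ineq:kappa} gives $|\inner{b_i}{d_j}|\le\kappa$ for all $i,j$ in the block. Moreover, Lemma~\ref{lem:step}(b) with $m=j-1$ gives $\sum_{p<i<j}w_i\inner{b_i}{d_j}^2\le\kappa^2w_j$, and so $\sum_{p<i<j}\inner{b_i}{d_j}^2\le2\kappa^2$. It thus follows from Lemma~\ref{lem:det} that
\[
\sum_{j=p+1}^q\mu_j^2\le4n\kappa^2\ln(W+1).
\]
Set $\theta=8n\kappa^2\ln(W+1)/W$. Using Lemma~\ref{lem:step}(a), the concavity of the logarithm, and the fact that $w_j/(A_q-A_p)\le2/W$ in the block, we obtain
\[
D_q(z)-D_p(z)\le\frac12\sum_{j=p+1}^qw_j\ln\mu_j^2\le\frac{A_q-A_p}2\ln\left(\frac2W\sum_{j=p+1}^q\mu_j^2\right)\le\frac{A_q-A_p}2\ln\theta.
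\]
Summing over the blocks and using the nonnegativity of the primal-dual gap, we have
\[
0\le D_l(z)\le A_k\ln\kappa+\frac{A_l-A_k}2\ln\theta.
\]
Therefore $\theta\ge\kappa^{-2A_k/(A_l-A_k)}$, which is \eqref{ineq:stretch}.
\end{proof}

We will use two choices of $z$. By Lemma~\ref{lem:centroid} with $K=K_k$ and $K'=K_l$, the centroid of $K_l$ satisfies \eqref{ineq:kappa} with
\begin{equation}\label{eq:kappa1}
    \kappa=3n\,V_k/V_l.
\end{equation}
The center $z$ of the ball in (A1) satisfies $s_i(z)\ge\eps$, while $\osc_{K_k}(s_i)\le\sqrt n$. Hence it satisfies \eqref{ineq:kappa} with
\begin{equation}\label{eq:kappa2}
    \kappa=2\sqrt n/\eps.
\end{equation}

\subsection{The classical stepsize}\label{subsec:classical}

Lemma~\ref{lem:double} doubles the size of a wall while shrinking the box by a factor polynomial in the number of cuts. The next lemma shows that a polynomial loss of volume is unavoidable whenever the number of cuts doubles.

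\begin{lemma}\label{lem:doubling}
Let $m_0=(648n^5)^2$. If a run of the classical ACCPM reaches $2m$ for some $m\ge2n$, then
\begin{equation}\label{ineq:doubling}
    \frac{V_m}{V_{2m}}\ge\left(\frac m{m_0}\right)^{1/8},\qquad m\le\frac{2^{14}n^6}{\eps^8}.
\end{equation}
\end{lemma}

\begin{proof}
We apply Proposition~\ref{prop:stretch} with $k=W=m$ and $l=2m$. Since $A_l=2A_k$ and $\ln(m+1)\le\sqrt m$, we obtain $\sqrt m\le8n\kappa^4$. The choices \eqref{eq:kappa1} and \eqref{eq:kappa2} give the two inequalities in \eqref{ineq:doubling}, respectively.
\end{proof}

The second inequality in \eqref{ineq:doubling} is weaker than the bound of \cite{gly}. We include it only to keep the paper self-contained.

\begin{proposition}\label{prop:upper}
For every $n\ge2$ and $\eps\in(0,1/4)$, we have
\begin{equation}\label{ineq:upper}
    N(n,\eps)\le\min\left\{4m_0\cdot2^{4\sqrt{n\log_2(\sqrt n/\eps)}},\ \frac{2^{16}n^6}{\eps^8}\right\}.
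\end{equation}
\end{proposition}

\begin{proof}
Suppose that a run reaches $l$. If $l\ge4n$, then Lemma~\ref{lem:doubling} with $m=\lfloor l/2\rfloor$ shows that $l$ is at most the second term in \eqref{ineq:upper}. This is trivially true if $l<4n$.

For the first term, we may assume that $l\ge2m_0$. Let $R\ge1$ be the largest integer with $2^Rm_0\le l$. Multiplying the first inequality in \eqref{ineq:doubling} over $m=2^rm_0$, $r=0,\ldots,R-1$, and using \eqref{ineq:vol}, we obtain
\[
2^{R(R-1)/16}\le\frac{V_{m_0}}{V_{2^Rm_0}}\le\left(\frac{\sqrt n}\eps\right)^n.
\]
Hence $R\le1+4\sqrt{n\log_2(\sqrt n/\eps)}$. Since $l<2^{R+1}m_0$, the proposition follows.
\end{proof}

Combining the lower and upper bounds gives the main result of the paper.

\begin{theorem}\label{thm:main}
There are absolute constants $c_1,c_2>0$ such that for every $n\ge2$ and $\eps\in(0,1/4)$,
\[
c_1\left(\ln n+\min\{L,\sqrt{nL}\}\right)\le\ln N(n,\eps)\le c_2\left(\ln n+\min\{L,\sqrt{nL}\}\right).
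\]
In particular, $N(2,\eps)$ is not bounded by any polynomial in $\ln(1/\eps)$, and $N(n,2^{-n})=2^{\Theta(n)}$.
\end{theorem}

\begin{proof}
Write $\rho=\min\{L,\sqrt{nL}\}$ and $N=N(n,\eps)$. Theorem~\ref{thm:lower} gives $N\ge n\ge2$ and $2^{\rho/68}\le6N\le N^4$. These two bounds imply the first inequality.

If $L\le n$, then $\rho=L$, and the second term in \eqref{ineq:upper} gives $\ln N={\cal O}(\ln n+\rho)$. If $L>n$, then $\rho=\sqrt{nL}$ and $\log_2(\sqrt n/\eps)\le3L$, so the first term gives the same estimate. The last two claims are the special cases $n=2$ and $L=n\ln2$.
\end{proof}

\subsection{A polynomial variant}\label{subsec:constant}

Under the classical stepsize, the dual iterate $\pi_m$ needs $m$ steps to forget half of its mass. The resisting oracle exploits exactly this long memory. A constant stepsize gives a memory of fixed length, although every cut keeps a positive weight and continues to restrict the center. The following theorem shows that this change is enough to make the method polynomial.

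\begin{theorem}\label{thm:constant}
Let $W=\lceil10^5n^3\ln n\rceil$ and $\tau_m=2^{-1/W}$ for every $m\ge2n$. Then, on every instance satisfying (A1) and (A2), ACCPM$(\{\tau_m\})$ finds a point of $C$ within
\[
{\cal O}\left(n^4\ln^2n\,\ln\frac n\eps\right)
\]
oracle calls.
\end{theorem}

\begin{proof}
By \eqref{eq:weights}, both $A_m$ for $m\ge2n$ and $w_m$ for $m>2n$ are geometric sequences with ratio $2^{1/W}$. Hence the condition on the weights in Proposition~\ref{prop:stretch} holds. Let $b=\lceil\log_2(1+\ln(6n))\rceil$. We claim that $V_l<V_k/2$ whenever $k\ge2n$ and the run reaches $l=k+bW$.

Suppose not. By \eqref{eq:kappa1}, condition \eqref{ineq:kappa} then holds with $\kappa=6n$. Since $A_l=2^bA_k$, we have
\[
\frac{2A_l}{A_l-A_k}=2+\frac2{2^b-1}\le2+\frac2{\ln(6n)}.
\]
Proposition~\ref{prop:stretch} thus gives $W/\ln(W+1)\le288e^2n^3<2200n^3$. On the other hand, $\ln(W+1)\le\ln(10^5n^4)\le21\ln n$, so that $W/\ln(W+1)\ge4700n^3$. This contradiction proves the claim.

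It follows from the claim and \eqref{ineq:vol} that the oracle returns fewer than $bW(1+n\log_2(\sqrt n/\eps))$ cuts. Since $b={\cal O}(\ln n)$, the theorem follows.
\end{proof}

\section{Concluding remarks}\label{sec:conclusion}

This paper determines the worst-case complexity of the classical ACCPM for convex feasibility up to an absolute constant in the exponent, and shows that the method is not polynomial in any dimension $n\ge2$. It traces this behavior to the stepsize $1/(m+1)$, and it shows that a suitable constant stepsize gives a polynomial number of oracle calls.

Several questions remain open.
First, we have not optimized the constants in Theorem~\ref{thm:main}, and we do not know whether $\ln N(2,\eps)/\sqrt L$ converges as $\eps\to0$.
Second, consider minimizing a Lipschitz convex function over the cube to a prescribed accuracy in function value. Our upper bounds apply to this problem, with $C$ a sublevel set. Our lower bound does not settle it, because the function in Proposition~\ref{prop:function} takes extremely small values at the late queries.
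Third, Theorem~\ref{thm:constant} counts oracle calls for exact weighted centers, and its dependence on $n$ is worse than that of \cite{vaidya,lsw}. It would be interesting to know whether a larger constant stepsize closes this gap, and whether the weighted centers can be updated with few Newton steps.

\appendix
\section{Technical results and deferred proofs}\label{sec:technical}

\subsection{Technical results}

The first lemma is a form of the determinant argument of \cite{nesterov95,gly}. A similar statement is used to bound the eluder dimension of linear functions in \cite{rvr}.

\begin{lemma}\label{lem:det}
Let $\kappa>0$, and let $b_1,\ldots,b_W,d_1,\ldots,d_W\in\R^n$ satisfy $|\inner{b_i}{d_j}|\le\kappa$ for all $i,j$ and $\sum_{i<j}\inner{b_i}{d_j}^2\le2\kappa^2$ for all $j$. Then
\[
\sum_{j=1}^W\inner{b_j}{d_j}^2\le4n\kappa^2\ln(W+1).
\]
\end{lemma}

\begin{proof}
Projecting the vectors $d_j$ onto the span of the vectors $b_i$ changes none of the inner products. We may therefore assume that the vectors $b_i$ span $\R^r$ for some $1\le r\le n$. Define the positive definite matrices
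\[
G_j=\frac1W\sum_{i=1}^Wb_ib_i^\top+\sum_{i<j}b_ib_i^\top,\qquad j=1,\ldots,W+1.
\]
The assumptions give $\inner{d_j}{G_jd_j}\le3\kappa^2$. Let $\xi_j=\inner{b_j}{d_j}^2/(3\kappa^2)\in[0,1/3]$. By the Cauchy--Schwarz inequality, $\xi_j\le\inner{b_j}{G_j^{-1}b_j}$, and hence
\[
\frac{\det G_{j+1}}{\det G_j}=1+\inner{b_j}{G_j^{-1}b_j}\ge1+\xi_j\ge e^{3\xi_j/4},
\]
where the last inequality uses $\ln(1+\xi)\ge\xi/(1+\xi)$. Since $G_{W+1}=(W+1)G_1$, multiplying over $j$ gives $\frac34\sum_j\xi_j\le n\ln(W+1)$. This is the desired inequality.
\end{proof}

The second lemma converts a bound on volumes into a bound on slacks.

\begin{lemma}\label{lem:centroid}
Let $K'\subset K$ be convex bodies in $\R^n$, let $z$ be the centroid of $K'$, and let $s$ be an affine function that has a unit gradient and is nonnegative on $K'$. Then
\[
\osc_K(s)\le2n\,\frac{\vol K}{\vol K'}\,s(z).
\]
\end{lemma}

\begin{proof}
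Let $S$ be the largest $(n-1)$-dimensional volume of a section of $K$ by a level set of $s$. The body $K$ contains the two cones over this section whose apexes are a maximizer and a minimizer of $s$ on $K$. Hence $\vol K\ge S\osc_K(s)/n$. For $r\ge0$, the set $\{y\in K':s(y)\le r\}$ has volume at most $Sr$. Therefore
\[
s(z)\vol K'=\int_{K'}s(y)\,dy\ge\int_0^\infty\max\{\vol K'-Sr,0\}\,dr=\frac{(\vol K')^2}{2S}.
\]
Eliminating $S$ from the two estimates proves the lemma.
\end{proof}

\subsection{Proof of Proposition \ref{prop:function}}\label{subsec:pf-function}

\begin{proof}
Consider the run constructed in the proof of Proposition~\ref{prop:lower}. Denote by $C_0$ the ball chosen there, and let $j$ range over $2n+1,\ldots,M$. Each $s_j$ is positive on $C_0$ and at the queries $x_m$ with $j\le m<M$. Choose $\eta>0$ smaller than all of these values. Then choose $\omega\in(0,1)$ such that $\omega|\eta-s_j(x_m)|<\eta$ for all $j$ and all $2n\le m<M$. Define
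\[
f(y)=\max\left\{0,\ \max_{j}\ \omega^j\left(\eta-s_j(y)\right)\right\}.
\]
This function is convex and piecewise linear, and it vanishes on $C_0$. Hence $C=\{y\in[0,1]^n:f(y)=0\}$ satisfies (A1).

At the query $x_{j-1}$, the piece with index $j$ has the value $\omega^j\eta>0$. The pieces with smaller indices are negative by the choice of $\eta$, and those with larger indices are less than $\omega^j\eta$ by the choice of $\omega$. Thus $f$ is positive and differentiable at $x_{j-1}$, and $-\nabla f(x_{j-1})$ is a positive multiple of $a_j$. By convexity, normalized negative subgradients of $f$ provide a separation oracle for $C$ on the cube, and this oracle reproduces the run.
\end{proof}

\end{document}
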